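\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cM}{\mathcal M}
\newcommand{\DR}{\mathsf{DR}}
\newcommand{\Ob}{\mathsf{Ob}}
\newcommand{\sG}{\mathsf G}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}

\title{Moduli of curves in tori \textit{\&} general contact orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
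We study maps from $n$-punctured curves of arbitrary genus $g$ to a torus of arbitrary dimension $r$, with fixed contact orders at infinity. For contact orders outside a hypersurface, the obstructed maps have at most $2g-1$ moduli, independently of $n$ and $r$. If moreover $n\geq rg+3$, the moduli space is normal of the expected dimension, and we classify its irreducible components. If $n\geq (r+2)g$, it is smooth everywhere for a density one set of contact orders. We apply these results to tropical realizability in all genera. The proofs use Hodge theory, functional transcendence, and o-minimal point counting.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Ranganathan, Santos-Parker, and Wise desingularized the principal component of the space of genus $1$ logarithmic maps to a toric variety, and used it to determine which tropical curves of genus $1$ are realizable~\cite{RSW}. In genus $1$, the locus of maps from smooth curves is easy to understand and the difficulty lies at the boundary. In higher genus this locus can itself have components of excess dimension. We show that it is well behaved, in every genus and every target dimension, when the contact orders are general.

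\noindent
{\bf I. The principal component.} We prove theorems of Brill--Noether and Severi type on the existence, dimension, singularities, and irreducible components of spaces of curves in tori. The generality assumption is placed on the discrete data alone. The curve and its markings are arbitrary.

\noindent
{\bf II. Realizability in higher genus.} We show that, for almost all slopes, the realizability of a tropical curve is governed by an inequality at each vertex of positive genus, with exceptions only from torsion packets.

\subsection{Curves in tori}
We work over $\CC$ and fix $g\geq 2$, $n\geq 2$, and $r\geq 1$. Let $L\subset \ZZ^n$ be the lattice of vectors with sum zero. A \textbf{contact matrix} is an $r\times n$ matrix $A=(a_{ij})$ with rows in $L$. Its columns $a_1,\ldots,a_n\in\ZZ^r$ are the contact orders. Maps $C\smallsetminus\{p_1,\ldots,p_n\}\to \Gm^r$ with these contact orders form a $\Gm^r$-torsor over the higher double ramification locus
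\[
\DR_A=\Bigl\{(C,p_1,\ldots,p_n)\ :\ \mathcal O_C\bigl(\textstyle\sum_j a_{ij}p_j\bigr)\simeq \mathcal O_C \text{ for all } i\Bigr\}\subset \cM_{g,n}.
\]
The closure of this torsor in the space of logarithmic stable maps to a toric compactification of $\Gm^r$ is the principal component. We give $\DR_A$ its structure as the zero scheme of the Abel--Jacobi section of $\mathcal J^r$, where $\mathcal J$ is the universal Jacobian. Its expected dimension is
\[
\rho=3g-3+n-rg.
\]
A point is \textbf{unobstructed} if the section vanishes transversally there, that is, if $\DR_A$ is smooth of dimension $\rho$ at the point. A statement holds for \textbf{general} $A$ if it holds for all contact matrices outside some hypersurface in $L_\CC^r$.

\begin{mainthm}\label{thm:A}
The following hold for general $A$.
\begin{enumerate}
\item The obstructed locus of $\DR_A$ has dimension at most $2g-1$. In particular, if $\rho\geq 2g+1$ and $\DR_A$ is nonempty, it is a normal local complete intersection of pure dimension $\rho$.
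\item If $n\geq rg+3$, the irreducible components of $\DR_A$ are in bijection with the orbits of $\Sp_{2g}(\ZZ)$ on
\[
\ZZ^{2g}\otimes\bigl(\ZZ^r/\langle a_1,\ldots,a_n\rangle\bigr).
\]
In particular $\DR_A$ is nonempty, and it is irreducible exactly when the contact orders generate $\ZZ^r$.
\end{enumerate}
\end{mainthm}

Part (1) is a case of Theorem~\ref{thm:kleiman}, which gives transversality to any prescribed smooth subvariety of $\cM_{g,n}$. Part (2) is proved in Section~\ref{sec:components}.

\subsection{Almost all contact orders}
Theorem~\ref{thm:A} leaves room for small obstructed loci. To control these we count contact matrices. Put $d=r(n-1)$, so that the number of $A$ with entries bounded by $T$ has order $T^d$. A statement holds for \textbf{almost all} $A$ if it holds for a proportion of them tending to $1$ as $T\to\infty$.

Call $(C,p_1,\ldots,p_n)$ a \textbf{partial torsion packet} if all the classes $p_i-p_j$ become torsion in one nonzero quotient of the Jacobian of $C$. When the Jacobian is simple, this means that all the $p_i-p_j$ are torsion.

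\begin{mainthm}\label{thm:B}
Fix $\varepsilon>0$. For all but $O(T^{d-1+\varepsilon})$ contact matrices with entries bounded by $T$, the following hold.
\begin{enumerate}
\item Every obstructed point of $\DR_A$ is a partial torsion packet. In particular, if $\rho<0$ then $\DR_A$ consists of partial torsion packets.
\item If $n\geq (r+2)g$, then $\DR_A$ is everywhere smooth of dimension $\rho$.
\end{enumerate}
Moreover, if $\rho\geq 0$ and $n>r$, then $\DR_A$ has an unobstructed point for almost all $A$.
\end{mainthm}

The proof occupies Section~\ref{sec:counting}.

Hyperelliptic curves explain the form of both theorems. If $n\leq 2g+2$ and $A$ is even, then $\DR_A$ contains the $(2g-1)$-dimensional family of hyperelliptic curves marked at Weierstrass points. This family is obstructed whenever $\rho<2g-1$. Even matrices have positive density, so the bound $2g-1$ is attained, and torsion packets cannot be dropped from Theorem~\ref{thm:B}(1).

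Some generality is also necessary. If the $a_j$ come in equal pairs, hyperelliptic curves marked at conjugate pairs of points give a family of dimension $2g-1+n/2$. This exceeds $\rho$ for all $n<2(r-1)g+4$.

\subsection{Tropical curves with general slopes}
Let $\sG$ be a stable graph with legs, and write $g(v)$ and $n(v)$ for the genus and valence of a vertex. The balanced assignments of slopes in $\ZZ^r$ to its edges and legs form a lattice. We assume that, for each vertex $v$ of positive genus, every component of $\sG\smallsetminus\{v\}$ contains a leg. This ensures that every balanced choice of slopes at $v$ extends to $\sG$.

\begin{mainthm}\label{thm:C}
For almost all balanced slope assignments on $\sG$, every tropical map to $\RR^r$ with these slopes and with rational edge lengths has the following properties. It is realizable if
\[
n(v)\geq \max\{\,r+1,\ (r-3)g(v)+3\,\}
\]
at every vertex of positive genus. If the inequality fails at such a vertex $v$, then in any realization with residue field $\CC$, the pointed curve at $v$ is a partial torsion packet.
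\end{mainthm}

This is proved in Section~\ref{sec:tropical}. We also bound there the dimension of the realizable locus in every cone, superabundant or not, whose legs have general slopes.

\subsection{Motivation for the argument}
A map $f$ to the torus is determined, up to translation, by the differentials $d\log f_i$. The space of all $r$-tuples of logarithmic differentials is a vector bundle over $\cM_{g,n}$, and the loci $\DR_A$ are the fibers of its period map over lattice points. Obstructed maps are critical points of the period map. Sard's theorem says nothing about a countable set of values, so a substitute is needed.

If many lattice points are critical values, the Pila--Wilkie theorem produces an algebraic family of critical values. The Ax--Schanuel theorem then gives an algebraic family of obstructed tuples with small unipotent monodromy. The same conclusion holds if a single fiber has a critical locus of positive dimension. Our main step, Proposition~\ref{prop:estimate}, shows that for generic residues such a defect must involve \emph{all} the differences $p_i-p_j$ at once. This produces $g+n-2$ independent quadratic differentials that annihilate the relevant deformations, and leaves $2g-1$ moduli.

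\subsection{Severi varieties and unlikely intersections}
For $r=1$ the loci $\DR_A$ are Hurwitz spaces. For $r=2$ they are closely related to Severi varieties, whose dimension theory is due to Zariski~\cite{Zar} and whose irreducibility in the plane is due to Harris~\cite{Har}. Lang and Tyomkin showed that sublattices give extra components on toric surfaces~\cite{LT}. The normal bundle has rank one in that setting, which is what makes the dimension accessible. For larger $r$, the geometry is understood in genus $1$~\cite{BN,CK,RSW,Spe}, and the virtual classes have been studied in all genera~\cite{MR}. We know of no earlier version of Theorem~\ref{thm:A} for $g\geq 2$ and $r\geq 3$.

Components of excess dimension belong to the subject of the Zilber--Pink conjecture. Its geometric part is treated in~\cite{BU,Gao}, and recent preprints on the arithmetic part include~\cite{BCGT,OAI1,OAI2}. We do not use the latter. A singular point on a component of the expected dimension need not be an atypical intersection, so our smoothness and normality statements ask for something different. Tangencies with subgroups have been studied on elliptic surfaces~\cite{CDMZ,UU} and in split semiabelian varieties~\cite{BCO}. The toric Bertini theorem of~\cite{FMZ} is another result in which integer exponents play the role of general coefficients.

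Several of our steps adapt known arguments. Proposition~\ref{prop:AL} is an Ax--Lindemann statement of the kind proposed by Klingler--Lerer~\cite{KL} and proved for abelian differentials by Bakker--Tsimerman~\cite{BT}. The constructibility argument in Section~\ref{sec:dimension} is of the kind used in~\cite{BU}. The existence statement in Theorem~\ref{thm:B} follows the Betti map method of~\cite{ACZ,ES,Gao}, and the gluing in Section~\ref{sec:tropical} follows~\cite{CFPU,NS}.

We do not construct a logarithmically smooth compactification in higher genus, and we do not characterize realizability for superabundant curves such as those of~\cite{Koy}. The hypersurface excluded in Theorem~\ref{thm:A} is not made explicit.

\subsection{User's guide}
Section~\ref{sec:prelim} sets up the period map and states the results we quote. Section~\ref{sec:general} contains the main estimate and the proof of Theorem~\ref{thm:A}. Point counting enters only in Section~\ref{sec:counting}, and tropical geometry only in Section~\ref{sec:tropical}.

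\section{Preliminaries}\label{sec:prelim}

Except when counting components, we may pass to a finite \'etale cover of $\cM_{g,n}$. We fix a connected cover $M$ that is a smooth quasi-projective variety. We write a point of $M$ as $x=(C,p_1,\ldots,p_n)$ and put $D=\sum p_j$.

\subsection{Periods of logarithmic differentials}
The groups $V=H^1(C\smallsetminus D)$ and $H=H^1(C)$ form admissible variations of mixed Hodge structure on $M$, with an exact sequence
\[
0\to H\to V\xrightarrow{\ \res\ } L\to 0.
\]
Here $L$ is constant of type $(1,1)$, and $F^1V=H^0(\omega_C(D))$. We divide periods by $2\pi i$, so that the integral classes in $F^1V$ are the forms $d\log f$. We identify $V_\CC/F^1$ with $H^{0,1}$.

Since $H_\RR\to H^{0,1}$ is bijective, the residue map has a unique real splitting
\[
\beta_x\colon L_\RR\to V_\RR\cap F^1V.
\]
It is real analytic in $x$. Up to sign, the class of $\lambda\in L$ in the Jacobian $H_\RR/H_\ZZ$ is the difference between $\beta_x(\lambda)$ and an integral lift of $\lambda$.

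For $A\in L^r_\CC$ with rows $\lambda_1,\ldots,\lambda_r$, and a linear map $u$ defined on $L$, put
\[
e_A(u)=(u(\lambda_1),\ldots,u(\lambda_r)).
\]
For integral $A$, the point $x$ lies in $\DR_A$ exactly when $e_A(\beta_x)$ is integral.

Let $E\to M$ be the total space of $(F^1V)^r$, with points $y=(x,\eta)$ and residue map $\res\colon E\to L_\CC^r$. Over a simply connected open set $B\subset M$, a flat trivialization gives the holomorphic \textbf{period map}
\[
\Pi\colon E|_B\to V_\CC^r.
\]
It is linear and injective on each fiber of $E$. Its differential $d\Pi$ is the Gauss--Manin derivative of the tautological section, so it is a globally defined algebraic map of vector bundles on $E$.

\subsection{Obstructions}
For $t\in T_xM=H^0(\omega_C^2(D))^\vee$, the connection induces a linear map $\phi_t\colon F^1V\to H^{0,1}$. It is the cup product with $t$, so up to a nonzero constant,
\begin{equation}\label{eq:cup}
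\langle \phi_t\eta,\theta\rangle=\langle t,\theta\eta\rangle\qquad\text{for }\theta\in H^0(\omega_C).
\end{equation}
If $\xi\in T_yE$ lies over $t$, then $d\Pi(\xi)\equiv\phi_t\eta$ modulo $(F^1V)^r$. We split $\phi_t$ into the two maps
\[
\kappa_t=\phi_t|_{H^{1,0}},\qquad u_t=\phi_t\circ\beta_x\in\Hom(L,H^{0,1}).
\]

For a smooth locally closed subvariety $S\subset M$, define a closed subset of $E|_S$ by
\[
\Ob_S=\{(x,\eta)\ :\ \text{the map } T_xS\to (H^{0,1})^r,\ t\mapsto\phi_t\eta,\text{ is not surjective}\}.
\]
At $x\in\DR_A$, the differential of the Abel--Jacobi section is $t\mapsto\pm\phi_t\eta$, where $\eta=e_A(\beta_x)$. Thus its restriction to $S$ fails to vanish transversally at $x$ exactly when $(x,\eta)\in\Ob_S$. By~\eqref{eq:cup},
\begin{equation}\label{eq:syzygy}
\Ob_M=\Bigl\{(x,\eta)\ :\ \textstyle\sum_i\theta_i\eta_i=0\text{ for some nonzero }\theta\in H^0(\omega_C)^r\Bigr\}.
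\end{equation}

\subsection{Monodromy}
Let $Y$ be a smooth connected variety mapping to $M$. Let $G$ be the identity component of the Zariski closure of the monodromy of $V$ on $Y$. It acts trivially on $L$, so
\[
U=\ker\bigl(G\to\GL(H)\bigr)
\]
is a rational subspace of $\Hom(L,H)$, acting on $V$ by $v\mapsto v+u(\res v)$. These subspaces form a local system on $Y$. Neither $G$ nor $U$ changes when $Y$ is replaced by a dense open subset.

We use three standard facts. The group $G/U$ is reductive, by Deligne's semisimplicity theorem. The group $G$ is normal in the Mumford--Tate group at a very general point of $Y$~\cite[Theorem~1]{And}. Finally, the monodromy invariants of an admissible variation form a constant subvariation; this is the theorem of the fixed part~\cite{SZ}.

\begin{lemma}\label{lem:hodge}
The local system $U$ is a subvariation of Hodge structure of $\Hom(L,H)$, and $\beta$ is locally constant on $Y$ modulo $U_\RR$. In particular, $u_t\in U_\CC$ whenever $t$ is the image of a tangent vector to $Y$.
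\end{lemma}

\begin{proof}
By normality, $U$ is a Hodge substructure at very general points. By continuity it is one everywhere.

Pass to a finite cover on which the monodromy lies in $G$. Let $\widetilde V\subset\Hom(L,V)$ be the preimage of $\QQ\cdot\mathrm{id}_L$. The action of $G$ on $\widetilde V/U$ factors through the reductive group $G/U$, so the invariants surject onto $\QQ$. They form a constant mixed Hodge structure with weights $-1$ and $0$. It therefore contains a real class in $F^0$ that lifts $1$. In each fiber of $\widetilde V/U$ the only such class is $\beta$, so $\beta$ is flat modulo $U_\RR$. The last assertion follows because $u_t$ is the $H^{0,1}$-component of the derivative of $\beta$.
\end{proof}

\subsection{Maps of maximal rank}
The following observation goes back to Flanders~\cite{Fla}.

\begin{lemma}\label{lem:rank}
If $e$ has maximal rank in a vector space of linear maps, then $e'(\ker e)\subset\operatorname{im}e$ for every $e'$ in that space.
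\end{lemma}

\begin{proof}
Otherwise, in bases adapted to the kernel and image of $e$, some minor of $e+se'$ of size $\operatorname{rank}(e)+1$ has a nonzero linear term in $s$.
\end{proof}

For a rational subspace $U\subset\Hom(L,H)$ and $A\in L^r_\RR$, let $K_A(U)$ be the largest subspace $K\subset H_\RR$ with $K^r\subset e_A(U_\RR)$. It is a proper subspace unless $e_A(U_\RR)=H^r_\RR$. It is a real Hodge substructure if $U$ is a Hodge substructure, and it is rational if $A$ is rational. Applying the lemma to $e'=e_{A'}$, for matrices $A'$ with one nonzero row, gives the following.

\begin{corollary}\label{cor:kernel}
If $A$ maximizes the rank of $e_A|_U$, then every element of $\ker(e_A|_{U_\RR})$ maps $L$ into $K_A(U)$.
\end{corollary}

We call $A\in L_\CC^r$ \textbf{transcendental} if its $d$ coordinates are real and algebraically independent over $\QQ$. Such matrices are Zariski dense, and they maximize the rank for every rational $U$.

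\subsection{Transcendence and point counting}
For $Y$ as above, fix a base point $y_0$. Flat transport to $y_0$ defines a leaf in the algebraic bundle of isomorphisms $V_{\CC,y}\to V_{\CC,y_0}$. Its Zariski closure $\Omega$ is irreducible, and is a torsor over $Y$ under the Zariski closure of the monodromy~\cite[Section~2]{BT}. We use the Ax--Schanuel theorem in the following form.

\begin{theorem}[{\cite{BT,BCFN}}]\label{thm:AS}
Let $Z$ be an irreducible analytic germ that is Zariski dense in $Y$. Then the Zariski closure in $\Omega$ of its lift to the leaf has dimension at least $\dim Z+\dim G$.
\end{theorem}

Definable sets are taken in the o-minimal structure $\RR_{\mathrm{an},\exp}$, which admits analytic cell decomposition~\cite{DM}.

\begin{theorem}\label{thm:definable}
There is a finite cover of $M$ by simply connected definable open sets $B$ over which $\Pi$ is definable and $\beta$ is bounded.
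\end{theorem}

One takes products of discs and sectors in a normal crossings compactification. Definability is~\cite[Theorem~1.2]{BM}. Boundedness of the real splitting of an admissible variation on such sets is due to Brosnan and Pearlstein~\cite{BP}; see also~\cite[Section~5]{BBKT}.

The last result we quote is the block form of the Pila--Wilkie theorem~\cite{PW}.

\begin{theorem}[{\cite[Theorem~3.6]{Pil}}]\label{thm:PW}
Let $\{X_s\}$ be a definable family of subsets of $\RR^k$, and let $\varepsilon>0$. There are finitely many definable families of sets, called blocks, with the following properties. Each block lies in a semialgebraic set of the same dimension. Uniformly in $s$, the rational points of $X_s$ of height at most $T$ are covered by $O(T^\varepsilon)$ blocks contained in $X_s$.
\end{theorem}

\section{Maps to tori with general contact orders}\label{sec:general}

In this section we prove Theorem~\ref{thm:A}. The first two propositions are also the geometric input for Theorem~\ref{thm:B}.

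\subsection{Algebraic families of critical values}

\begin{proposition}\label{prop:AL}
Let $W\subset V_\CC^r$ be an irreducible closed algebraic subvariety. Let $Z$ be an irreducible analytic component of $\Ob_S|_B\cap\Pi^{-1}(W)$ on which $\Pi$ has generic rank $\dim W$. Then the Zariski closure of $Z$ in $\Ob_S$ has a smooth dense open subset $Y$ such that, for every $y\in Y$,
\begin{equation}\label{eq:saturated}
d\Pi(T_yY)\supset e_{\res(y)}(U_\CC),
\end{equation}
and the kernel of $d\Pi$ on $T_yY$ has dimension at least $\dim Z-\dim W$.
\end{proposition}

\begin{proof}
Let $Y_1$ be the smooth locus of the Zariski closure. Choose a smooth point $y_0$ of $Z$ that lies in $Y_1$ and in no other component of $\Ob_S|_B\cap\Pi^{-1}(W)$, and at which $\Pi|_Z$ has rank $\dim W$. Form $\Omega$ over $Y_1$. Evaluation on the tautological tuple gives a $G$-equivariant morphism $\tau\colon\Omega\to V^r_\CC$, which restricts to $\Pi$ on the leaf.

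Let $X$ be the Zariski closure of $G\cdot W$. The set $\tau^{-1}(X)$ is closed, $G$-stable, and dominates $Y_1$, so it equals $\Omega$. The image of $\tau$ is $G$-stable and contains an analytic open subset of $W$, so it is dense in $X$. The largest open subset of $X$ over which all fibers have dimension $\dim\Omega-\dim X$ is $G$-stable, and hence meets $W$. The Zariski closure of the lifted germ of $Z$ dominates $W$. Theorem~\ref{thm:AS} therefore gives
\[
\dim Z+\dim G\leq \dim W+\dim\Omega-\dim X,
\]
that is,
\begin{equation}\label{eq:fiber}
\dim Z-\dim W\leq\dim Y_1-\dim X.
\end{equation}

Near $y_0$, the fiber of $\Pi|_{Y_1}$ through $y_0$ agrees with that of $\Pi|_Z$, and has dimension $\dim Z-\dim W$. By semicontinuity and~\eqref{eq:fiber}, the generic rank of $d\Pi$ on $Y_1$ is at least $\dim X$. It is at most $\dim X$ because $\tau$ takes values in $X$.

Let $Y$ be the Zariski open set on which the rank is $\dim X$. The claim about the kernel is~\eqref{eq:fiber}. Near any $y\in Y$, the period map is a submersion onto a local branch of $X$. The connected group $G$ preserves $X$, so its vector fields are tangent to this branch. The vector field of $u\in U_\CC$ takes the value $e_{\res(y)}(u)$ at $\Pi(y)$, which proves~\eqref{eq:saturated}.
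\end{proof}

Since $Y\subset\Ob_S$, the space $d\Pi(T_yY)$ does not surject onto $(H^{0,1})^r$. It follows from~\eqref{eq:saturated} that
\begin{equation}\label{eq:defect}
e_{\res(y)}(U_\CC)\neq H^r_\CC\qquad\text{for all }y\in Y.
\end{equation}

\subsection{The main estimate}

\begin{proposition}\label{prop:estimate}
Let $Y$ be as in Proposition~\ref{prop:AL}, and let $y=(x,\eta)\in Y$ have transcendental residue matrix $A$. There is a subspace $R\subset T_yY$ such that
\begin{enumerate}
\item $R$ contains the kernel of $d\Pi$ on $T_yY$,
\item $R$ and $T_yY$ have the same image under $d\res$,
\item the image of $R$ in $T_xM$ has dimension at most $2g-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard $A$ as a constant. Then $e=e_A\colon U_\RR\to H_\RR^r$ is a morphism of polarizable real variations of Hodge structure on $Y$. By semisimplicity, there is a morphism of variations $\sigma\colon H^r_\RR\to U_\RR$ with $e\sigma e=e$. The subvariation $K=K_A(U)$ is proper by~\eqref{eq:defect}, so its rank is $2b$ for some $b<g$.

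\smallskip\noindent
{\sc The subspace.} For $\xi\in T_yY$ lying over $t\in T_xM$, put
\[
\Theta(\xi)=e\sigma(\phi_t\eta)\in e(U_\CC)\cap (H^{0,1})^r,
\]
and let $R=\ker\Theta$. Since $\Theta$ factors through $d\Pi$, assertion (1) holds.

Given $\xi$, use~\eqref{eq:saturated} to choose $\xi'\in T_yY$ with $d\Pi(\xi')=\Theta(\xi)$. Then $d\res(\xi')=0$ and $\Theta(\xi')=\Theta(\xi)$. Thus $\xi-\xi'\in R$, which proves (2).

\smallskip\noindent
{\sc Lifting all the residues.} Write $\eta=e_A(\beta_x)+\alpha$ with $\alpha\in (H^{1,0})^r$. Put $w=\sigma(\alpha)$, an element of $U_\CC\cap\Hom(L,H^{1,0})$. We have $u_t\in U_\CC$ by Lemma~\ref{lem:hodge}. We also have $\sigma(\kappa_t\alpha)=\kappa_t\circ w$, because $\sigma$ is a morphism of variations. Therefore
\[
\phi_t\circ(\beta_x+w)=u_t+\kappa_t\circ w\in U_\CC,
\qquad
\Theta(\xi)=e\bigl(\phi_t\circ(\beta_x+w)\bigr).
\]
If $\xi\in R$, Corollary~\ref{cor:kernel} shows that $\phi_t\circ(\beta_x+w)$ maps all of $L$ into $K^{0,1}$. Since $K$ is a subvariation, $\phi_t$ also maps $K^{1,0}$ into $K^{0,1}$.

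\smallskip\noindent
{\sc Quadratic differentials.} Define
\[
P=K^{1,0}\oplus(\beta_x+w)(L_\CC)\subset H^0(\omega_C(D)),
\qquad
Q=(K^{0,1})^\perp\subset H^0(\omega_C).
\]
These spaces are nonzero, of dimensions $b+n-1$ and $g-b$. We have shown that $\phi_t(P)\subset K^{0,1}$ for every $t$ in the image of $R$. By~\eqref{eq:cup}, every such $t$ annihilates the span $Q\cdot P\subset H^0(\omega_C^2(D))$.

A product of nonzero differentials is nonzero, so the kernel of $Q\otimes P\to Q\cdot P$ misses the Segre variety. This gives Hopf's bound
\[
\dim Q\cdot P\geq\dim Q+\dim P-1=g+n-2.
\]
The image of $R$ thus has dimension at most $(3g-3+n)-(g+n-2)=2g-1$.
\end{proof}

\subsection{The obstructed locus}\label{sec:dimension}

\begin{lemma}\label{lem:closed}
For each $k$, the points of $\Ob_S$ at which the fiber of $\Pi|_{\Ob_S}$ has local dimension at least $k$ form a Zariski closed set.
\end{lemma}

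\begin{proof}
The fibers are the intersections of $\Ob_S$ with the flat leaves in the total space of $V^r|_S$. Choose \'etale coordinates on $S$ and lift the coordinate vector fields horizontally. The Taylor coefficients of a regular function along the leaf through $y$ are its iterated derivatives along these fields, so they are regular functions of $y$.

Apply this to local equations for $\Ob_S$. If $(\mathcal R_y,\mathfrak m)$ is the local ring of the fiber at $y$, the length of $\mathcal R_y/\mathfrak m^{l+1}$ is the corank of a matrix of regular functions. It is therefore upper semicontinuous in the Zariski topology. By Noether normalization of the associated graded ring, $\dim\mathcal R_y\geq k$ if and only if this length is at least $\binom{l+k}{k}$ for every $l$. This is an intersection of closed conditions.
\end{proof}

\begin{theorem}\label{thm:kleiman}
Let $S\subset M$ be smooth and locally closed. For general $A$, the scheme $S\cap\DR_A$ is smooth of codimension $rg$ in $S$, away from a closed subset of dimension at most $2g-1$.
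\end{theorem}

\begin{proof}
Let $\Sigma\subset\Ob_S$ be the closed set of Lemma~\ref{lem:closed} for $k=2g$. Suppose that a point of $\Sigma$ has transcendental residue matrix $A$. Apply Proposition~\ref{prop:AL} with $W$ a point and $Z$ a component of the fiber with $\dim Z\geq 2g$. Every point of the resulting $Y$ has residue matrix $A$, and the kernel of $d\Pi$ on $T_yY$ has dimension at least $2g$. This kernel injects into $T_xM$, because $\Pi$ is linear and injective on the fibers of $E$. This contradicts Proposition~\ref{prop:estimate}.

The constructible set $\res(\Sigma)$ therefore misses a Zariski dense set, so it lies in a hypersurface. Let $A$ be a contact matrix outside this hypersurface. On $S\cap\DR_A$ the vector $e_A(\beta_x)$ is integral, hence locally constant. The map $x\mapsto (x,e_A(\beta_x))$ thus embeds each germ of the nontransverse locus in a fiber of $\Pi|_{\Ob_S}$, and these fibers have dimension at most $2g-1$.
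\end{proof}

Taking $S=M$ gives the first assertion of Theorem~\ref{thm:A}(1). The scheme $\DR_A$ is locally cut out by $rg$ equations, so all its components have dimension at least $\rho$. If $\rho\geq 2g+1$, it is therefore a local complete intersection of dimension $\rho$ that is regular in codimension one. It is normal by Serre's criterion.

\subsection{Irreducible components}\label{sec:components}

\begin{proof}[Proof of Theorem~\ref{thm:A}(2)]
Let $\mathcal C^n\to\cM_g$ be the $n$-fold fiber power of the universal curve, and let $\mathcal D\subset\mathcal C^n$ be the zero scheme of the Abel--Jacobi section. The hypothesis on $n$ says that $\rho\geq 3g$.

\smallskip\noindent
{\sc Colliding points.} The space $\mathcal C^n$ is stratified by copies of $\cM_{g,k}$, indexed by partitions of the markings into $k$ parts. On each stratum, the section is the one given by summing the columns of $A$ over the parts. These sums are surjective linear functions of $A$, so we may assume that they are general whenever $k\geq 2$.

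If the section is transverse on a stratum at some point, then it is transverse on $\mathcal C^n$ at that point. The stratum with $k=1$ has dimension $3g-2$. By part (1), it follows that $\mathcal D$ is smooth of dimension $\rho$ away from a set of dimension at most $3g-2\leq\rho-2$. Hence $\mathcal D$ is normal of pure dimension $\rho$.

Part (1) also shows that $\mathcal D$ meets each stratum with $k<n$ in dimension less than $\rho$. Thus $\DR_A$ is dense in $\mathcal D$, and its irreducible components correspond to the connected components of $\mathcal D$.

\smallskip\noindent
{\sc Connected fibers.} We may assume that any $r$ columns of $A$ are independent. Let $N_A\subset\ZZ^r$ be the lattice generated by the columns. For a curve $C$ with Jacobian $J$, the Abel--Jacobi map factors as
\[
C^n\xrightarrow{\ \psi\ } N_A\otimes J\longrightarrow J^r.
\]
We claim that $\psi$ is surjective with connected fibers.

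At a critical point of $\psi$, there is a nonzero $\theta\in H^0(\omega_C)^r$ such that $\sum_i a_{ij}\theta_i$ vanishes at $p_j$ for every $j$. Suppose that exactly $s$ of these $n$ forms vanish identically. Then $s<r$, and $\theta$ varies in a projective space of dimension $(r-s)g-1$. Given $\theta$, there are finitely many choices for the other $n-s$ points. The critical locus therefore has dimension at most $rg-1\leq n-2$. In particular, $\psi$ is surjective.

Let $C^n\to X\to N_A\otimes J$ be the Stein factorization. If the finite map were ramified along a divisor, a divisor of $C^n$ dominating it would consist of critical points. By purity, the finite map is \'etale. It has degree one because $\psi$ is surjective on integral first homology. This proves the claim.

\smallskip\noindent
{\sc Counting.} Let $\mathcal K\to\cM_g$ be the kernel of the isogeny $N_A\otimes\mathcal J\to\mathcal J^r$. The map $\mathcal D\to\mathcal K$ is proper and surjective with connected fibers, so it induces a bijection on connected components. The finite \'etale cover $\mathcal K$ has fiber $H_1(C,\ZZ)\otimes(\ZZ^r/N_A)$, and the monodromy group of $H_1(C,\ZZ)$ is $\Sp_{2g}(\ZZ)$. The result follows.
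\end{proof}

\section{Unobstructedness for almost all contact orders}\label{sec:counting}

In this section we prove Theorem~\ref{thm:B}. Fix an open set $B$ from Theorem~\ref{thm:definable}. An obstructed point $x\in B\cap\DR_A$ gives a point $(x,e_A(\beta_x))$ of $\Ob_M|_B$. If the entries of $A$ are bounded by $T$, its period vector is integral of size $O(T)$.

\subsection{Covering the integral points}
A \textbf{cell} will mean a connected definable real analytic manifold $\Delta\subset\Ob_M|_B$ on which $\Pi$ is real. We call it \textbf{full} if the real dimension of $\Pi(\Delta)$ equals the complex dimension of its Zariski closure in $V^r_\CC$.

\begin{lemma}\label{lem:cover}
The points of $\Ob_M|_B$ with integral periods of size at most $T$ are covered by $O(T^\varepsilon)$ full cells, drawn from finitely many definable families independent of $T$.
\end{lemma}

\begin{proof}
We prove this uniformly for any definable family $\{X_s\}$ of subsets of $\Ob_M|_B$ with real periods, by induction on $\max_s\dim\Pi(X_s)$. By Theorem~\ref{thm:PW}, the integral points of $\Pi(X_s)$ are covered by $O(T^{\varepsilon/2})$ blocks. Decompose the preimages of the blocks in $X_s$ into analytic cells, uniformly in the parameters. A cell whose image has the dimension of its block is full. The remaining cells form definable families with images of smaller dimension, and we apply the inductive hypothesis to them with $\varepsilon/2$.
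\end{proof}

If $\dim\res(\Delta)<d$, then $\res(\Delta)$ contains $O(T^{d-1})$ matrices with entries bounded by $T$, uniformly in $\Delta$. Indeed, it is a union of boundedly many sets that each project injectively to a coordinate hyperplane. We may discard all such cells.

Fix a full cell $\Delta$ with $\dim\res(\Delta)=d$, and let $W$ be the Zariski closure of $\Pi(\Delta)$. Since $\Delta$ is connected and analytic, $W$ is irreducible and $\Delta$ lies in one component $Z$ of $\Ob_M|_B\cap\Pi^{-1}(W)$.

The generic rank of $\Pi|_Z$ is $\dim W$. Otherwise $\Pi(Z)$ would be a countable union of complex manifolds of smaller dimension, and these cannot cover a submanifold of $V_\RR^r$ of real dimension $\dim W$. Proposition~\ref{prop:AL} now provides a variety $Y$, which dominates $L^r_\CC$. By~\eqref{eq:defect} and semicontinuity of rank,
\begin{equation}\label{eq:alldefect}
e_A(U_\CC)\neq H^r_\CC\qquad\text{for every }A\in L^r_\CC.
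\end{equation}

\subsection{Torsion packets}

\begin{proposition}\label{prop:packet}
There is a nonzero polynomial on $L^r_\CC$ of degree at most $2gr$, depending on $\Delta$, with the following property. If $(x,\eta)\in\Delta$ has integral periods and the polynomial does not vanish at its residue matrix, then $x$ is a partial torsion packet.
\end{proposition}

\begin{proof}
The smooth points of $Z$ lying in $Y$ form a connected dense subset of $Z$. Along this subset, $U$ is constant in the trivialization over $B$. By Lemma~\ref{lem:hodge} and continuity, $U$ is a Hodge substructure at every point of $Z$, and $\beta$ is constant on $Z$ modulo $U_\RR$. We may therefore write
\[
\beta_x\equiv b_0+\sum_{k\geq 1} c_kb_k \pmod{U_\RR}
\]
along $Z$. Here $b_0$ is a rational splitting of $\res$, the other $b_k$ lie in $\Hom(L,H_\QQ)$, and the real numbers $1,c_1,c_2,\ldots$ are linearly independent over $\QQ$. Put $U^+=U+\sum_{k\geq1}\QQ b_k$. For our polynomial we take a minor of $e_A|_{U^+}$ of the largest size that does not vanish identically.

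Suppose that $A$ is integral, that this minor is nonzero at $A$, and that $e_A(\beta_x)$ is integral. Then $\sum c_ke_A(b_k)$ is rational modulo $e_A(U_\RR)$. By linear independence, $e_A(b_k)\in e_A(U)$ for all $k\geq 1$. Hence $e_A(U^+)=e_A(U)$, and so
\[
K:=K_A(U^+)=K_A(U).
\]
This is a rational Hodge substructure of $H$ at $x$, and it is proper by~\eqref{eq:alldefect}.

The element $\beta_x-b_0$ of $U^+_\RR$ has rational image under $e_A$. It is thus the sum of a rational element and an element of the kernel. By Corollary~\ref{cor:kernel}, the map $\beta_x$ is rational modulo $K$. This says that every element of $L$ is torsion in the nonzero quotient of the Jacobian defined by $K$.
\end{proof}

A nonzero polynomial of bounded degree vanishes on $O(T^{d-1})$ matrices with entries bounded by $T$, uniformly in its coefficients. Summing over the $O(T^\varepsilon)$ cells and the finitely many sets $B$ proves Theorem~\ref{thm:B}(1).

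\subsection{Smoothness}
Theorem~\ref{thm:B}(2) follows from the next proposition, which shows that every cell was discarded when $n\geq(r+2)g$.

\begin{proposition}
If a variety $Y\subset\Ob_M$ as in Proposition~\ref{prop:AL} dominates $L^r_\CC$, then $n<(r+2)g$.
\end{proposition}

\begin{proof}
For $r=1$ the set $\Ob_M$ is the zero section, so we must have $r\geq2$. After shrinking $Y$, we may assume that $\res\colon Y\to L_\CC^r$ is smooth, and that a nowhere zero algebraic family of relations $\theta$ as in~\eqref{eq:syzygy} has been chosen on $Y$. We may also assume that the set $I$ of markings at which all the $\theta_i$ vanish is constant. The polar part of the relation at $p_j$ gives the identity
\begin{equation}\label{eq:polar}
\sum_i a_{ij}\,\theta_i(p_j)=0
\end{equation}
on $Y$, for each $j$.

Choose $y\in Y$ with transcendental residue matrix, and take $R$ from Proposition~\ref{prop:estimate}. It surjects onto $L_\CC^r$. The vectors in $R$ that map to zero in $T_xM$ form a subspace of codimension at most $2g-1$. Along such a vector, the derivative $\dot\theta$ lies in $H^0(\omega_C(-\sum_{j\in I}p_j))^r$. By Clifford's theorem, this space has dimension at most
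\[
r\bigl(g-|I|/2\bigr)\leq rg-|I|.
\]
Requiring also that $\dot\theta\in\CC\theta$, we obtain a subspace $R'\subset R$ of codimension at most
\[
(2g-1)+(rg-|I|-1).
\]

Differentiating~\eqref{eq:polar} along $R'$ gives $\sum_i\dot a_{ij}\theta_i(p_j)=0$. For $j\notin I$ these are nonzero conditions on distinct columns of $\dot A$. Any $n-1$ columns of an element of $L_\CC^r$ can be chosen freely, so at least $n-|I|-1$ of the conditions are independent. Comparing codimensions gives
\[
n-|I|-1\leq (r+2)g-|I|-2.\qedhere
\]
\end{proof}

\subsection{Existence}\label{sec:existence}
For $A\in L^r_\RR$, consider the Betti map
\[
b_A\colon B\to V^r_\RR\cap\res^{-1}(A),\qquad x\mapsto e_A(\beta_x).
\]
Its target is an affine space under $H^r_\RR\simeq (H^{0,1})^r$, and its differential is $t\mapsto\phi_t(b_A(x))$. It is therefore a submersion at $x$ exactly when $(x,b_A(x))\notin\Ob_M$.

\begin{lemma}\label{lem:betti}
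If $\rho\geq0$, $n>r$, and $A$ is transcendental, then $b_A$ is a submersion at some point.
\end{lemma}

\begin{proof}
The map $t\mapsto\phi_t$ is injective on a dense Zariski open set $M^\circ$. Indeed, for a general pointed curve, the products $H^0(\omega_C)\cdot H^0(\omega_C(D))$ span $H^0(\omega_C^2(D))$. Their span contains $H^0(\omega_C^2)$ by Noether's theorem. A form with poles at $p_i$ and $p_j$, times a holomorphic form vanishing at $p_j$ but not at $p_i$, has its only pole at $p_i$.

Suppose that $b_A$ is nowhere a submersion. Since $\rho\geq0$, its fibers have positive dimension on an open set where its rank is constant. Choose a Hodge generic point $x\in M^\circ$ in that set. The fiber of $\Pi|_{\Ob_M}$ through $(x,b_A(x))$ has a component $Z$ of positive dimension containing this point. Let $Y$ be given by Proposition~\ref{prop:AL}, and shrink it so that it lies over $M^\circ$.

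As $Z$ contains a Hodge generic point, $Y$ and $M$ have the same generic Mumford--Tate group. Hence $G$ is normalized by the algebraic monodromy group of $M$, which is $\Hom(L,H)\rtimes\Sp(H)$. It follows that $U=U_0\otimes H$ for a subspace $U_0\subset L_\QQ^\vee$. By~\eqref{eq:defect} and the transcendence of $A$, we have $\dim U_0<r\leq n-1$, and $e_A$ is injective on $U_\CC$.

For $\gamma\in G$, taking commutators shows that $\Hom(L,(\gamma-1)H)\subset U$. Since $U_0\neq L_\QQ^\vee$, the element $\gamma$ acts trivially on $H$. By the theorem of the fixed part, $\kappa_t=0$ along $Y$.

Now let $\xi\in T_yY$ lie in the kernel of $d\Pi$, and let $t$ be its image in the tangent space of $M$. Then $e_A(u_t)=0$, so $u_t=0$ and $\phi_t=0$. Thus $t=0$ and $\xi=0$. This contradicts Proposition~\ref{prop:AL}, since $\dim Z>0$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:B}. Fix a point $x_0$ given by the lemma. The real matrices $A$ for which $b_A$ is not a submersion at $x_0$ form a proper algebraic subset. Let $\Xi\subset[-1,1]^d$ be a finite union of closed boxes avoiding it.

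By compactness, there are $\delta>0$ and a neighborhood $B'$ of $x_0$ such that, for every $A\in\Xi$, the map $b_A$ is a submersion on $B'$ and $b_A(B')$ contains a ball of radius $\delta$. Since $b_A$ is linear in $A$, the image contains a ball of radius $T\delta$ when $A\in T\Xi$. If $T$ is large and $A$ is integral, this ball contains a lattice point. A preimage in $B'$ is an unobstructed point of $\DR_A$. The complement of $\Xi$ can be given arbitrarily small volume, so such a point exists for almost all $A$. \qed

This argument also applies when $g=1$ and $n>r$. In that case Lemma~\ref{lem:betti} is immediate from~\eqref{eq:syzygy}, because the $\eta_i$ are linearly independent.

\section{Realizability for higher genus tropical curves}\label{sec:tropical}

We use the conventions of~\cite[Section~4]{RSW}. In particular, realizations are taken over valued extensions of the trivially valued field $\CC$.

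\subsection{General slopes \textit{\&} superabundance}
Let $\mathsf E$ be the set of edges of $\sG$, with chosen orientations. A balanced slope assignment $m$ determines a linear map
\[
c_m\colon\RR^{\mathsf E}\to H^1(\sG,\RR)^r,\qquad \ell\mapsto[(\ell_em_e)_e].
\]
Up to translation, tropical maps with slopes $m$ are the vectors in $\ker c_m$ with positive entries. They are superabundant when $c_m$ is not surjective.

\begin{lemma}\label{lem:closing}
If $m$ maximizes the rank of $c_m$ and there is a tropical map with slopes $m$, then $c_m$ is surjective.
\end{lemma}

\begin{proof}
Let $\ell$ be its vector of edge lengths. By Lemma~\ref{lem:rank}, the image of $c_m$ contains $c_{m'}(\ell)$ for every balanced $m'$, and in particular for every $m'\in H_1(\sG,\RR)^r$. The map $H_1(\sG,\RR)^r\to H^1(\sG,\RR)^r$ sending $m'$ to $c_{m'}(\ell)$ comes from the positive definite form $\sum\ell_e|m'_e|^2$, so it is surjective.
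\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}
Let $A_v$ be the matrix of outgoing slopes at $v$. When $g(v)>0$, our assumption on $\sG$ makes the linear map $m\mapsto A_v$ surjective. For almost all $m$, we may therefore apply Lemma~\ref{lem:closing}, assume that each such $A_v$ has maximal rank, and apply Section~\ref{sec:counting} to it.

Suppose that the inequality fails at $v$. In a realization, the reductions of the coordinate functions show that the pointed curve at $v$ lies in $\DR_{A_v}$. If $n(v)\leq r$, the rows of $A_v$ span the degree zero divisors on the special points over $\QQ$, so all their differences are torsion. Otherwise $g(v)\geq 2$ and the expected dimension of $\DR_{A_v}$ is negative, so Theorem~\ref{thm:B}(1) applies.

Suppose now that all the inequalities hold, and let $F$ be the tropical map. After rescaling and translating, we may assume that its edge lengths and vertex positions are integral. Choose an unobstructed point $C_v$ of each $\DR_{A_v}$. In positive genus it exists by Section~\ref{sec:existence}, and in genus $0$ any pointed curve will do. Glue these to form a stable curve with dual graph $\sG$.

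Let $(z,q)$ be coordinates on its versal deformation, where $z$ deforms the pointed components and $q_e$ smooths the node $e$. Substituting $q_e=\zeta_es^{\ell_e}$ gives a logarithmic curve over $\CC[\zeta_e^{\pm1}][[z,s]]$. The coordinates of $F$ are piecewise linear functions, and so define $r$ line bundles on this curve~\cite[Section~2]{RSW}. By balancing, they have multidegree zero. They thus give a section $\nu$ of the $r$th power of the generalized Jacobian, which for $s\neq0$ is the Abel--Jacobi section of the slopes of the legs.

Over $s=0$, this group is an extension of $\prod_vJ(C_v)^r$ by $H^1(\sG,\Gm)^r$. The image of $\nu$ in the abelian quotient is the product of the Abel--Jacobi sections of the $A_v$. It is independent of $\zeta$, and it vanishes transversally at $z=0$.

At the node $xy=\zeta_es^{\ell_e}$ of an edge from $v$ to $w$, the line bundles have local generators
\[
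s^{F(v)}x^{m_e}=\zeta_e^{m_e}\,s^{F(w)}y^{-m_e}.
\]
Changing $\zeta$ therefore translates $\nu$ by a homomorphism $\Gm^{\mathsf E}\to H^1(\sG,\Gm)^r$ whose differential is $\pm c_m$. This homomorphism is smooth and surjective by Lemma~\ref{lem:closing}.

It follows that $\nu$ vanishes at some point with $z=s=0$, and is transverse there in the variables $(\zeta,z)$. By Hensel's lemma, its zero scheme has a section over $\CC[[s]]$. The generic fiber is a smooth pointed curve with the prescribed skeleton, together with a map to $\Gm^r$ with the prescribed contact orders. The difference between its tropicalization and $F$ is balanced and has slope zero on the legs, so it is constant. A translation by the torus removes this constant. \qed

\subsection{Superabundant cones}
Theorem~\ref{thm:A} also constrains tropical maps whose graph and internal slopes are arbitrary.

\begin{corollary}
Let $A$ be general and suppose that $\rho\geq 2g-1$. If a tropical map of genus $g$ with contact matrix $A$ is realizable, then the edge lengths of its stable model span a $\QQ$-vector space of dimension at most $\rho$.
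\end{corollary}

\begin{proof}
By Theorem~\ref{thm:A}(1), we have $\dim\DR_A\leq\rho$. The pointed curve of a realization is therefore defined over a valued field of transcendence degree at most $\rho$ over $\CC$. The edge lengths lie in the divisible hull of its value group, and Abhyankar's inequality bounds the rational rank of that group by $\rho$.
\end{proof}

Thus, in a cone of such tropical maps whose dimension modulo translation is $\rho+k$, every realizable point satisfies at least $k$ further independent rational linear equations. In genus $1$, equations of this kind are supplied by well-spacedness.

\end{document}
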